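\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\Q}{\mathscr{Q}}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Self-repelling Gaussian random fields]{Self-Repelling Gaussian Random Fields up to the Critical Dimension for Double Points}
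\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $N$-parameter fractional Brownian field of index $H$ in $\R^d$ has double points exactly when $Hd<2N$. We construct the Edwards measure, which penalizes these points, on the torus for every $N$ and every coupling constant in the whole range $N<Hd<2N$. Finitely many local polynomial counterterms suffice. The limit is always $\sigma$-finite. It is finite when $H(d+4)<N+4$, and it has infinite mass for some larger $H$. The results apply to self-avoiding polymers and membranes.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a fractional Brownian field of index $H\in(0,1)$, with $N$ parameters and values in $\R^d$. An \emph{$m$-multiple point} of $X$ is a value taken at $m$ distinct parameters. By the work of K\^ono \cite{Kono}, Goldman \cite{G81} and Rosen \cite{R84}, such points exist if $mN>(m-1)Hd$ and do not exist if $mN<(m-1)Hd$. Talagrand \cite{T98} excluded them in the case of equality, and Dalang, Lee, Mueller and Xiao \cite{DLMX} extended this to a wide class of Gaussian fields. In particular, $X$ has double points if and only if $Hd<2N$.

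A principal reason for studying double points is the model of Edwards \cite{E65}. It describes a polymer ($N=1$) or, following \cite{KN}, a membrane ($N\ge2$) by the formal measure
\begin{equation}\label{formal}
\exp\Big(-g\iint\delta\big(X(x)-X(y)\big)\,dx\,dy\Big)\,d\P,\qquad g>0.
\end{equation}
Can \eqref{formal} be given a meaning whenever there are double points to penalize?

For Brownian motion the measure was constructed by Varadhan \cite{V69} in $d=2$, and by Westwater \cite{W80} and Bolthausen \cite{B93} in $d=3$. The last two constructions rely on independent increments. For fractional Brownian motion with $N=1$, Rosen \cite{R87} and Hu and Nualart \cite{HN} renormalized the double integral by centering when $Hd<3/2$. Grothaus, Oliveira, da Silva and Streit \cite{GOSS} constructed the measure for $Hd\le1$, with $g$ small if $Hd=1$; see \cite{AKLN} for a recent account. For self-avoiding manifolds, David, Duplantier and Guitter \cite{DDG} established renormalizability to all orders of perturbation theory.

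We give a nonperturbative construction for all $N$ in the entire range $N<Hd<2N$, which is the range where the double integral diverges like a power. As $Hd$ approaches $2N$, arbitrarily many orders in $g$ diverge. Moreover, once $H$ reaches the Flory exponent $(N+2)/(d+2)$, the divergent terms depend on the derivatives of the field. We remove them by local counterterms. The resulting measure turns out to have infinite mass for some $H$, so the general theorem has to be stated for $\sigma$-finite measures.

As in \cite{T98,DLMX}, we split the field into independent scales and distinguish good and bad cubes. We use a finite range decomposition (cf.\ \cite{BGM}), a flow of cumulants with a separate treatment of large fields \cite{Ben,Pol}, and a projection onto local polynomials (cf.\ \cite{BS}). The main additional difficulty is that distant parameters interact. We record the interacting pairs of cubes in a graph and delete edges wherever the image is crowded. Deleting edges can only increase the weight, and crowding is rare because $Hd>N$. Thus only graphs of small degree need to be considered.

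Section 2 states the results. Section 3 contains the Gaussian estimates and the renormalized expansion, and Section 4 the main estimate. The theorems are proved in Section 5, and Section 6 treats polymers and membranes.

The letter $K$ denotes constants that do not depend on the cutoff or the scales, and $c$ denotes positive ones. Exponents denoted by $C$ depend only on $N,d,H$. We write $O(R^\infty)$ for a quantity that is $O(R^q)$ for every $q$.

\section{Assumptions and the main results}

To avoid boundary counterterms we work on $\T=(\R/\mathbb Z)^N$.

\begin{assumption}\label{as}
The field $X:\T\to\R^d$ is centered, stationary and Gaussian, with i.i.d.\ components. The Fourier coefficients of their covariance are proportional to $|k|^{-N-2H}$ for $k\ne0$, with $\E(X_1(x+u)-X_1(x))^2\sim|u|^{2H}$ as $u\to0$. Moreover, $0<H<1$ and $N<Hd<2N$.
\end{assumption}

This assumption is in force throughout. Set
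\[
\kappa=2N-Hd\in(0,N),\qquad p=\frac{Hd-N}{1-H}.
\]
Functions are taken modulo constants. Let $\mathscr C^\alpha$ be the closure of the smooth functions for the H\"older norm $\|\cdot\|_\alpha$.

The cutoff $\e$ tends to $0$ along powers of $2$. Let $\gamma_\sigma$ be the $N(0,\sigma^2I_d)$ density. Let $\nabla_{\e,i}\f(x)=(\f(x+\e e_i)-\f(x-\e e_i))/2\e$, and write $\nabla_\e^\beta$ for iterated differences. A monomial $M$ in the components of the $\nabla_\e^\beta\f(x)$, $|\beta|\ge1$, has \emph{dimension} $[M]$ equal to the sum of $|\beta|-H$ over its factors. Let $\Q_j$ be the span of the monomials of even degree with $[M]\le N-j\kappa$. It is finite-dimensional, and it is $\{0\}$ for $j>N/\kappa$. Given $P_{\e,j}\in\Q_j$, put
\begin{equation}\label{action}
\A_\e(X)=g\iint_{\T^2}\gamma_{\e^H}\big(X(x)-X(y)\big)\,dx\,dy+\sum_{j\ge1}g^j\int_\T P_{\e,j}(X;x)\,dx,
\qquad d\mu^\e=e^{-\A_\e(X)}d\P.
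\end{equation}

\begin{theorem}\label{T1}
There are $P_{\e,j}\in\Q_j$ and $\alpha_0<H$ with the following property. For every $g>0$ and $\alpha\in(\alpha_0,H)$ there is a nonzero measure $\mu_g$ on $\mathscr C^\alpha$ such that
\[
\lim_{\e\to0}\int F(X)\,d\mu^\e=\int F\,d\mu_g
\]
for all bounded continuous $F$ with bounded support. Moreover, $\mu^\e(\|X\|_\alpha\le A)\le\exp(KA^C)$ for all $A\ge1$. Consequently, for $q$ large, the probability measures proportional to $e^{-\|X\|_\alpha^q}d\mu^\e$ converge weakly.
\end{theorem}

From now on the counterterms are those constructed in the proof of Theorem \ref{T1}.

\begin{theorem}\label{T2}
Suppose that $p<4$, that is, $H(d+4)<N+4$. Then the counterterm in \eqref{action} is $c_\e+a_\e\int_\T|\nabla_\e X|^2$, with $a_\e=0$ if $p<2$. For every $g>0$ the measure $\mu_g$ is finite, and the normalized measures $\mu^\e$ converge weakly on $\mathscr C^\alpha$ to the normalization of $\mu_g$.
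\end{theorem}

The next result shows that the interaction survives in the limit. Let $\langle\cdot,\cdot\rangle$ be the Cameron--Martin inner product of $X$. Put $e_p(z)=e^{-z}-\sum_{0\le i\le p/2}(-z)^i/i!$, which has the sign $(-1)^{\lfloor p/2\rfloor+1}$ for $z>0$.

\begin{theorem}\label{T3}
Suppose that $p$ is not an even integer. Let $h$ be smooth and nonconstant, and let $F\ge0$ be bounded and continuous, with bounded support and $F(0)>0$. Then
\[
\lim_{\lambda\to\infty}\lambda^{-p}\log\int F(\f-\lambda h)\,e^{\lambda\langle h,\f\rangle-\lambda^2\langle h,h\rangle/2}\,\mu_g(d\f)=-gW(h),
\]
where
\[
W(h)=(2\pi)^{-d/2}\int_\T\int_{\R^N}|u|^{-Hd}\,e_p\Big(\frac{|\nabla h(x)u|^2}{2|u|^{2H}}\Big)\,du\,dx\ne0.
\]
In particular, no two of the measures $\mu_g$ are proportional, and none is proportional to the law of $X$. If $p>2$ and $\lfloor p/2\rfloor$ is even, then $\mu_g$ has infinite mass.
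\end{theorem}

\begin{theorem}\label{T4}
Let $m\ge2$. Then $\mu_g$-almost every function has $m$-multiple points if $mN>(m-1)Hd$, and has none if $mN<(m-1)Hd$. In particular, the repulsion does not remove the double points.
\end{theorem}

\begin{remark}
Restricting a Gibbs measure to a ball to handle a focusing term goes back to \cite{LRS}. For Westwater's measure, multiple points were studied by Zhou; see the references in \cite{AKLN}. We do not decide whether $\mu_g$ is finite for the values $p\ge4$ not covered by Theorem \ref{T3}. We also leave open the case of equality in Theorem \ref{T4}, and we do not compare different regularizations.
\end{remark}

\section{Preliminaries}

Fix an integer $n$ with $(n+1)\kappa>N+4$. The scales $r,R,\rho,D$ are powers of $2$ in $[\e,r_0]$, where $r_0$ is a small constant depending on $N$ and $n$.

Let $\mathsf c=\mathsf k*\mathsf k$, where $\mathsf k\ge0$ is smooth, radial and supported in $\{|x|<1/2\}$. Normalize it by $2\int_0^\infty s^{2H-1}(\mathsf c(0)-\mathsf c(e_1/s))\,ds=1$. For dyadic $r\le r_0$, let the $Y^r$ be independent centered stationary Gaussian fields, with i.i.d.\ components of covariance
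\[
\int_{r/2}^r s^{2H-1}\mathsf c(x/s)\,ds .
\]
The covariance of $\sum_rY^r$ has Fourier coefficients $\int_0^{r_0}s^{2H+N-1}\widehat{\mathsf c}(sk)\,ds$. The integral over $(r_0,\infty)$ is nonnegative and decreases rapidly in $k$. We may therefore write $X=\f_{r_0}+\sum_rY^r$ with $\f_{r_0}$ smooth and independent of the $Y^r$.

We absorb all $Y^r$ with $r\le\e$ into $Y^{2\e}$, and set
\[
Y_{r,R}=\sum_{r<r'\le R}Y^{r'},\qquad \f_r=\f_{r_0}+Y_{r,r_0},\qquad L=R/r .
\]
Then $\f_\e=X$, while for $r>\e$ the field $\f_r$ is smooth and does not depend on $\e$. The restrictions of $Y_{r,R}$ to sets at distance at least $R$ are independent.

An \emph{$r$-cell} $I$ is a dyadic cube of side $r$. Its center is $x_I$, and $I^*$ is the concentric cube of side $A_0r$. With $A_0$ and $m_*$ large constants depending on $N$ and $n$, put
\[
v_r(\f,I)=\max_{1\le|\beta|\le m_*}r^{|\beta|-H}\sup_{I^*}|\partial^\beta\f|.
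\]
If $p\ge2$, define $w_r$ in the same way with $|\beta|\ge2$, and put $\zeta=2-H$. If $p<2$, put $w_r=v_r$ and $\zeta=1-H$. At the scale $r=\e$, where functions are only continuous, $v_\e(\f,I)$ means the infimum of $v_\e(\f',I)+\e^{-H}\sup_{I^*}|\f''|$ over $\f=\f'+\f''$ with $\f'$ smooth. The same convention applies to $w_\e$.

If $\f$ is smooth and the $r$-cell $I$ lies in the $R$-cell $J$, then
\begin{equation}\label{contr}
v_r(\f,I)\le L^{H-1}v_R(\f,J),\qquad w_r(\f,I)\le L^{-\zeta}w_R(\f,J).
\end{equation}
By scaling and summation of geometric series, $v_r(Y_{r,R},I)$, $v_r(\f_r,I)$ and $R^{-H}\sup_{J^*}|Y_{r,R}|$ have Gaussian tails, uniformly in the scales. The same holds for $R^{\alpha-H}$ times the $\alpha$-H\"older norm of $Y_{r,R}$ on $J^*$, for $\alpha<H$.

\begin{lemma}\label{anti}
Let $S\subset\T$, $x\in\T$, $z\in\R^d$ and $\delta\ge r^H$. Then
\[
\P\big(|Y_{r,R}(x)-z|\le\delta\ \big|\ Y_{r,R}|_S\big)\le K\delta^d\big(r\vee(\operatorname{dist}(x,S)\wedge R)\big)^{-Hd}.
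\]
\end{lemma}

\begin{proof}
We may assume $\operatorname{dist}(x,S)\wedge R\ge2r$. Let $r'$ be the largest scale not exceeding this number. Then $Y^{r'}(x)$ is independent of $Y^{r'}|_S$ and of the other scales, and its density is at most $Kr'^{-Hd}$.
\end{proof}

\begin{lemma}\label{hidden}
We have $v_r(\f_r,I)\le Kr^{\alpha-H}\|X\|_\alpha+\xi$, where $\xi$ is independent of $X$ and has a uniform Gaussian tail.
\end{lemma}

\begin{proof}
For $r=\e$ take $\xi=0$. For $r>\e$, the Fourier coefficients show that $\E(\f_r|X)$ is a constant multiple of $\int_r^\infty\Psi_s*X\,ds/s$. Here $\Psi=(-\Delta)^{H+N/2}\mathsf c$ and $\Psi_s=s^{-N}\Psi(\cdot/s)$. The derivatives of $\Psi$ have mean zero and are $O((1+|x|)^{-2N-2H})$. Hence $|\partial^\beta\Psi_s*X|\le Ks^{\alpha-|\beta|}\|X\|_\alpha$, which we integrate over $s\ge r$. The remainder $\f_r-\E(\f_r|X)$ is independent of $X$, and its covariance is dominated by that of $\f_r$.
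\end{proof}

A \emph{list} $\bt$ is a sequence of at most $2n$ points of $\T$, in which some disjoint pairs are marked as \emph{links}. Its first point is its \emph{base}. Its \emph{nodes} are the points $t+\e\beta$ with $t\in\bt$, $\beta\in\mathbb Z^N$ and $|\beta|_1\le N+1$. We take $m_*$ larger than the number of nodes. A \emph{kernel} $k(\bt;\f)$ is even in $\f$, is unchanged when a constant is added to $\f$, and depends only on the values of $\f$ at the nodes. We write $\int_xd\bt$ for the sum over the finitely many types of list and the integral over all points except the base, which is fixed at $x$.

A list is \emph{$r$-connected} if it is connected when we join linked points and points at distance at most $(2N+3)r$. It is \emph{$r$-short} if, in addition, all its links are shorter than $r$. Then its diameter is at most $C_0r$, where $C_0=2n(2N+3)$. We take $A_0$ so large that its nodes lie in $I^*$, where $I$ is the $r$-cell of the base. Let $v_r(\f,\bt)$ be the maximum of $v_r(\f,I)$ over the cells meeting $\bt$, and let $\osc_\bt\f$ be the diameter of $\f(\bt)$.

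Let $T_x\f$ be the polynomial of degree at most $N+1$ that has the same differences $\nabla_\e^\beta\f(x)$, $|\beta|\le N+1$, as $\f$. For a kernel $G$ with base $x$, expand $G(\bt;T_x\f)$ in powers of these differences and keep the monomials that lie in $\Q_j$. Call the result $\Loc_jG$. The map $\Loc_j$ is the identity on $\Q_j$. Choose $d_j\in[0,N+1]$ with $d_j>N-j\kappa$ such that every even monomial outside $\Q_j$ has dimension at least $d_j$.

\begin{lemma}\label{taylor}
Let $\rho<D\le R$, and let $\bt$ have diameter at most $C_0D$. Let $G(\f)=\E\,\Phi(\f+Y_{\rho,R})$, where $\Phi$ is a kernel on $\bt$. Put $v=v_R(\f,\bt)$. Suppose that $\|\Phi(\f+Y_{\rho,R})\|_{L^s}\le b(1+v)^Q$ for some $s>1$ and all smooth $\f$. Then the coefficient of $M$ in $\Loc_jG$ is at most $KbD^{[M]}$ in absolute value, and
\[
|G(\f)-\Loc_jG(\f)|\le Kb\,(D/R)^{d_j}(1+v)^{Q+C}.
\]
If $Q=0$, only the cell of the base is needed in $v$.
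\end{lemma}

\begin{proof}
Let $x$ be the base. For a polynomial $\pi$ of degree less than $m_*$, let $|\pi|$ be the largest coefficient of $D^{-H}\pi(x+D\,\cdot)$ in absolute value. Below, $Y^D$ denotes the original smooth field. Its covariance has compact support and positive integral, so convolution with it is a bijection of these polynomials.

Integrating $Y^D$ against a suitable polynomial over a ball therefore gives a Gaussian variable $\ell_\pi$ with the following properties. It is linear in $\pi$, its variance is at most $K|\pi|^2$, and its covariance with $Y_{\rho,R}(t)$ is $\pi(t)$ at every node $t$. By the Cameron--Martin formula,
\begin{equation}\label{CM}
G(\pi)=\E\big[\Phi(Y_{\rho,R})\exp(\ell_\pi-\tfrac12\E\ell_\pi^2)\big].
\end{equation}
Each derivative of $G$ on a bounded set of polynomials is thus at most $Kb$. This proves the first claim.

Put $\delta=D/R$. If $\delta^{1-H}v>1$, the second claim follows by bounding $G$ and $\Loc_jG$ separately. Suppose that $\delta^{1-H}v\le1$. We use Kergin interpolation \cite{Mic}: given nodes $z_0,\dots,z_l$ and a smooth function $\chi$, the polynomial
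\[
\pi(y)=\sum_{i=0}^l\int_{\text{simplex}}d^i\chi\Big(\sum_{k\le i}\lambda_kz_k\Big)[y-z_0,\dots,y-z_{i-1}]\,d\lambda
\]
agrees with $\chi$ at all the nodes. Take $\chi=\f-T_x\f$. By Taylor's formula, $D^{|\beta|-H}|\partial^\beta\chi|\le K\delta^{N+1}v$ on the convex hull of the nodes, for $|\beta|\le m_*$. Hence
\[
G(\f)=G(T_x\f+\pi)=G(T_x\f)+O(b\,\delta^{N+1}v).
\]
Now expand $G(T_x\f)$, to an order larger than $(N+1)/(1-H)$, in the variables $D^{|\beta|-H}\nabla_\e^\beta\f(x)$. These are $O(\delta^{|\beta|-H}v)$. The odd terms vanish, and the even terms outside $\Q_j$ have dimension at least $d_j$.
\end{proof}

We next define the effective action as a formal series modulo $g^{n+1}$:
\[
\V_r(x;\f)=\sum_{j\le n}g^j\V_{r,j}(x;\f),\qquad \V_r(\f)=\int_\T\V_r(x;\f)\,dx .
\]
Let $\V_\e(x;\cdot)$ be the integrand of \eqref{action} with respect to $dx$. For $r<R$ and $\psi=\f+Y_{r,R}$ we require
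\[
g\partial_g\V_R(x;\f)=\E\big[g\partial_g\V_r(x;\psi)\,e^{-\V_r(\psi)}\big]\big/\E\, e^{-\V_r(\psi)}.
\]
Integration in $x$ gives $e^{-\V_R(\f)}=\E e^{-\V_r(\psi)}$. So by the tower property this requirement holds for all $r<R$ once it holds for consecutive scales. In terms of joint cumulants it reads
\begin{equation}\label{flow}
\V_{R,j}(x;\f)=\sum_{l\ge1}\frac{(-1)^{l-1}}{(l-1)!}\sum_{j_1+\dots+j_l=j}\frac{j_1}{j}\,
\big\langle \V_{r,j_1}(x;\psi);\V_{r,j_2}(\psi);\dots;\V_{r,j_l}(\psi)\big\rangle .
\end{equation}

\begin{proposition}\label{pert}
The counterterms can be chosen so that, for $j\le n$ and $\e\le r\le r_0$,
\[
\V_{r,j}(x;\f)=P_{r,j}(\f;x)+\int_xk_{r,j}(\bt;\f)\,d\bt ,
\]
where $P_{r,j}\in\Q_j$ has constant coefficients, and $k_{r,j}$ is a kernel that vanishes unless $\bt$ is $r$-connected. For every $\kappa'<\kappa$ the following hold.
\begin{enumerate}
\item[(i)] The coefficient of $M$ in $P_{r,j}$ is $O(r^{j\kappa'-N+[M]})$.
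\item[(ii)] For each $\nu\ge0$ there are an exponent $Q(\nu)$, independent of $\kappa'$, and functions $\omega_{r,j}$, independent of $\e$, such that
\[
|k_{r,j}(\bt;\f)|\le\omega_{r,j}(\bt)\,(1+v_r(\f,\bt))^{Q(\nu)}(1+r^{-H}\osc_\bt\f)^{-\nu}.
\]
The integral of $\omega_{r,j}$ over any product of $r$-cells is at most $Kr^{j\kappa'}$. For $j=1$ and a link shorter than $r$, only the cell of the base is needed in $v_r$.
\item[(iii)] Fix $r$ and let $\e\to0$. Then the coefficients of $P_{r,j}$ converge, and so does $k_{r,j}(\bt;\f)$ for almost every $\bt$ and every smooth $\f$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may take $\kappa'$ so close to $\kappa$ that $2\kappa'>\kappa$ and $d_j>N-j\kappa'$ for all $j\le n$. We use induction on $j$, and regard $P_{r,j}$ as a kernel on lists of one point.

\emph{Definitions.} At scale $\e$, the kernel $k_{\e,1}$ is $\gamma_{\e^H}(\f(x)-\f(y))$ on a single link, and $k_{\e,j}=0$ for $j\ge2$. Put $q_\e=k_{\e,j}$. For $R>\e$, the terms with $l\ge2$ in \eqref{flow}, with $r=R/2$, involve only lower orders. Concatenating their lists gives a kernel $q_R$. By the finite range of $Y^R$, it vanishes unless $\bt$ is $R$-connected.

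Let $\1_R$ indicate that $\bt$ is $R$-short. Let $\mathcal E_{r,R}$ be the operation $k\mapsto\E k(\cdot+Y_{r,R})$, which maps $\Q_j$ bijectively onto itself. Define
\begin{align}
k_{R,j}&=(1-\1_R\Loc_j)\,\mathcal E_{R/2,R}\,k_{R/2,j}+q_R,\label{rk}\\
P_{R,j}&=\mathcal E_{R/2,R}P_{R/2,j}+\Delta_R,\qquad \Delta_R=\int_x\1_R\Loc_j\mathcal E_{R/2,R}\,k_{R/2,j}\,d\bt.\label{rP}
\end{align}
These definitions agree with \eqref{flow}. The kernels $k_{R,j}$ do not involve $P_{\e,j}$, and we determine $P_{\e,j}$ by the condition $P_{r_0,j}=0$. Since $1-\Loc_j$ annihilates $\Q_j$,
\begin{equation}\label{duh}
k_{R,j}=q_R+\sum_{\e\le\rho<R}(1-\1_R\Loc_j)\,\mathcal E_{\rho,R}\,q_\rho .
\end{equation}

\emph{Proof of (ii) for $j=1$.} On the link $(x,x+u)$ we have
\begin{equation}\label{first}
c_R:=\mathcal E_{\e,R}k_{\e,1}=\gamma_{\sigma_R(u)}\big(\f(x+u)-\f(x)\big),\qquad \sigma_R(u)\asymp\big(\e\vee(|u|\wedge R)\big)^H,
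\end{equation}
where $\sigma_R(u)^2$ is $\e^{2H}$ plus the variance of a component of the increment of $Y_{\e,R}$. This gives (ii) if $|u|\ge R$ or $R=\e$.

Otherwise let $D$ be the least scale with $D>\e\vee|u|$. Lemma \ref{taylor} applies with $\Phi=c_{D/2}\le KD^{-Hd}$. It gives the majorant
\[
KD^{-Hd}(D/R)^{d_1}\le KR^{-Hd}\big(1+(|u|/R)^{d_1-Hd}\big).
\]
This has the required integral because $d_1>Hd-N$. On short lists $R^{-H}\osc_\bt\f\le Kv_R$, so the last factor in (ii) is obtained by increasing $Q$.

\emph{Proof of (ii) for $j\ge2$.} By H\"older's inequality and the induction hypothesis, $q_\rho$ satisfies (ii) at scale $\rho$ for every $\nu$, with some majorant $\omega'_\rho$. Here we use that, for a $\rho$-connected concatenation of lists $\bt^i$,
\[
1+\rho^{-H}\osc_\bt\f\le K(1+v_\rho(\f,\bt))^{n}\prod_i(1+\rho^{-H}\osc_{\bt^i}\f).
\]

Choose $\varsigma\in(N,Hd)$ with $2N-\varsigma<2\kappa'$. Let $\delta_i$ be the distance from the $i$th point of $\bt$ to the preceding ones, and put
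\[
\beta(\bt)=\prod_{i\ge2}\Big(\frac{\rho}{\rho\vee(\delta_i\wedge R)}\Big)^{\varsigma}.
\]
Let $\psi=\f+Y_{\rho,R}$. Successive applications of Lemma \ref{anti} give
\[
\E(1+\rho^{-H}\osc_\bt\psi)^{-2nd}\le K\beta(\bt)^{Hd/\varsigma}.
\]
Also $1+R^{-H}\osc_\bt\f\le(1+\rho^{-H}\osc_\bt\psi)(1+R^{-H}\osc_\bt Y_{\rho,R})$. Use the bound for $q_\rho$ with exponent $\nu+2nd$. H\"older's inequality then gives, for some $s>1$,
\begin{equation}\label{Ls}
\|q_\rho(\bt;\psi)\|_{L^s}\le K\omega'_\rho(\bt)\beta(\bt)(1+v_R(\f,\bt))^{Q}(1+R^{-H}\osc_\bt\f)^{-\nu}.
\end{equation}

We integrate $\omega'_\rho\beta$ over a product of $R$-cells by summing over $\rho$-cells, one point at a time. The first point contributes $(R/\rho)^N$. Each later point contributes a constant, since $\varsigma>N$. If $\operatorname{diam}\bt\ge D$ with $D\le R$, then some $\delta_i$ is at least $D/2n$, and that point contributes $K(D/\rho)^{N-\varsigma}$. The integral over such lists is therefore at most
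\begin{equation}\label{count}
K\rho^{j\kappa'}(R/\rho)^N(D/\rho)^{N-\varsigma}.
\end{equation}

An $R$-connected list that is not $R$-short has diameter at least $R$. For these lists we take $D=R$ in \eqref{count}, and the sum over $\rho$ is at most $KR^{j\kappa'}$.

For an $R$-short list, let $D\in[2\rho,R]$ be the least scale with $\operatorname{diam}\bt\le C_0D$. Lemma \ref{taylor} and \eqref{Ls} give an additional factor $(D/R)^{d_j}$. The total is at most
\[
KR^{j\kappa'}\sum_{\rho<D\le R}(D/\rho)^{2N-\varsigma-j\kappa'}(R/D)^{N-j\kappa'-d_j}\le KR^{j\kappa'},
\]
because both exponents are negative. Summing the majorants over all dyadic $\rho\le R$, including those below $\e$, gives a function $\omega_{R,j}$ that does not depend on $\e$.

\emph{Proof of (i).} By translation invariance, (ii) and Lemma \ref{taylor} with $D=R$, the coefficient of $M'$ in $\Delta_R$ is $O(R^{j\kappa'-N+[M']})$. We have
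\[
P_{r,j}=-\sum_{r<R\le r_0}\mathcal E_{r,R}^{-1}\Delta_R .
\]
The inverse is Wick ordering. Since $\|\nabla_\e^\beta Y_{r,R}(x)\|_{L^2}\le Kr^{H-|\beta|}$, it turns $M'$ into monomials $M$ with coefficients $O(r^{[M]-[M']})$. As $j\kappa'-N+[M']<0$, the sum over $R$ gives (i).

\emph{Proof of (iii).} For $j=1$ the kernels converge by \eqref{first}. For $j\ge2$, each $q_\rho$ converges by the induction hypothesis and dominated convergence. So do $\mathcal E_{\rho,R}q_\rho$ and, by \eqref{CM}, the coefficients of its projection. The series \eqref{duh} has a summable majorant independent of $\e$, so $k_{R,j}$ converges. It follows that $\Delta_R$ and $P_{r,j}$ converge.
\end{proof}

The construction commutes with rotations and reflections of $\R^d$ and with the symmetries of the cube. If $p<4$, then $\Q_j$ contains only constants and quadratic monomials with at most three derivatives in total. By symmetry, each $P_{r,j}$ is then a constant plus a multiple of $|\nabla_\e\f|^2$. If $p<2$, it is a constant.

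We denote the short-range part of the first order by
\[
u_r(x;\f)=P_{r,1}(\f;x)+\int_{|u|<r}k_{r,1}((x,x+u);\f)\,du .
\]
The rest of $\V_{r,1}(x;\f)$ is $\int_{|u|\ge r}c_r\,du\ge0$.

\begin{lemma}\label{stiff}
Let $2\le p<4$ and $a>0$. Let $r$ be small, with $r=\e$ or $r^{1+a}\ge\e$. Suppose that $x\in I$, $w_r(\f,I)\le r^{-a/4}$ and $r^{1-H}|\nabla_\e\f(x)|\ge r^{-a}/8$. Then $u_r(x;\f)\ge c\,r^{\kappa-N-2a}$. Moreover, $a_\e\ge c\,\e^{\kappa-N+2-2H}$ for small $\e$.
\end{lemma}

\begin{proof}
Put $b=\nabla_\e\f(x)$, $v=r^{1-H}|b|$ and $z=|\f(x+u)-\f(x)|^2/2\sigma_r^2$. The condition $P_{r_0,1}=0$ determines the quadratic part of $P_{\e,1}$, and it gives
\begin{equation}\label{expl}
(2\pi)^{d/2}\big(u_r(x;\f)-u_r(x;0)\big)=\int_{|u|<r_0}\frac{|bu|^2}{2\sigma_{r_0}^{d+2}}\,du-\int_{|u|<r}\frac{1-e^{-z}}{\sigma_r^d}\,du .
\end{equation}
The first integral is at least $c|b|^2\e^{\kappa-N+2-2H}$. Together with Proposition \ref{pert}(i) for $j\ge2$, this gives the bound on $a_\e$. Also $u_r(x;0)\ge-Kr^{\kappa-N-a}$, by (i). If $r=\e$, the second integral is $O(\e^{\kappa-N})$ and we are done.

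If $r>\e$, write $1-e^{-z}=z-(z-1+e^{-z})$. The average of $2\sigma_r^2z$ over $\pm u$ is $|bu|^2+O((|u|\vee\e)^4r^{2H-4}v^2)$, and $0\le\sigma_{r_0}^2-\sigma_r^2\le K|u|^2r^{2H-2}$. Since $p<4$, the resulting errors are integrable, and the right side of \eqref{expl} is at least
\[
-Kr^{\kappa-N}v^2+\int_{|u|<r}\sigma_r^{-d}(z-1+e^{-z})\,du .
\]
The integrand is nonnegative. Restrict it to $r^{1+a}\le|u|<r$ and to a cone on which $|bu|\ge c|b||u|$. There $z\ge cv^2(|u|/r)^{2-2H}\ge2$. Since $p\ge2$, the integral is at least $c\,r^{\kappa-N}v^2\log(1/r)$.
\end{proof}

\section{The main estimate}

We choose parameters in the following order.
\begin{itemize}
\item Choose $\bar\kappa\in(0,\kappa)$, with $N-\bar\kappa<2\zeta$ if $p<4$.
\item Choose $\theta\in(0,1/3)$ so small that $C\theta<\min\{\bar\kappa,\kappa-\bar\kappa,1/(n+1)\}$ for each of the finitely many exponents $C$ in this section.
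\item Choose $\eta\in(0,H)$ with $2\eta d<\theta\min\{1/2,Hd-N\}$, and then $\nu$ with $\eta\nu\ge2N+6$.
\item Choose $a\in(0,\eta/2)$ with $aQ(\nu)\le1$.
\end{itemize}
Put $\alpha_0=H-a/20$ and $\tau=(H-\alpha)/2$. We use Proposition \ref{pert} with $\kappa'=\kappa-a/2$. A \emph{step} goes from a small scale $R$ to a scale $r\in[R^{1+3\theta},R^{1+\theta}]$ such that $r=\e$ or $r^{1+\theta}\ge\e$.

An $r$-cell is \emph{wild} for $\f$ if $w_r>r^{-a/4}$. A cell that is not wild is \emph{flat} if $v_r\le r^{-a}$, and \emph{stretched} otherwise. We call $\f$ flat at scale $r$ if all $r$-cells are flat. On a stretched cell the gradient is nearly constant, and $r^{1-H}|\nabla_\e\f|\ge r^{-a}/8$ throughout. Stretched cells occur only if $p\ge2$.

A \emph{graph} at scale $r$ is a symmetric set of pairs of $r$-cells that contains all \emph{adjacent} pairs, that is, those whose closures meet. It is \emph{admissible} if its degrees are at most $r^{-\theta}$. Two cells are \emph{near} for $\f$ if $|\f(x_I)-\f(x_{I'})|\le r^{H-\eta}$. Let $\Gamma_r(\f)$ consist of the adjacent pairs and the near pairs. Let $\G_r$ be the set of flat $\f$ for which $\Gamma_r(\f)$ is admissible.

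\begin{lemma}\label{dilute}
Fix a function $\f$, an $r$-cell $I$ and a union of at most $M$ $R$-cells. Let $Z$ be the number of $r$-cells in this union that are near $I$ for $\f+Y_{r,R}$. Then, for each integer $q\ge1$,
\[
\E Z^q\le K_q\big(r^{-\eta d}(1+ML^{N-Hd})\big)^q .
\]
If $R\to r$ is a step and $M\ge R^{-\theta/2}$, then $\P(Z>M)=O(R^\infty)$. Also $\P(\f_r+h\notin\G_r)=O(r^\infty)$, uniformly over $h$ with $\max_Iv_r(h,I)\le r^{-a/5}$.
\end{lemma}

\begin{proof}
Expand $Z^q$ and apply Lemma \ref{anti} to one cell at a time. The sum over each new cell is at most $Kr^{-\eta d}(q+ML^NL^{-Hd})$, because $Hd>N$. The second claim follows from Markov's inequality and the choice of $\eta$. For the third, take $R=r_0$ and use the Gaussian tail of $v_r(\f_r,I)$.
\end{proof}

Given a graph $\Gamma$ at scale $R\ge r$, let $\V_{r,j}(x;\f,\Gamma)$ be obtained by keeping only the lists all of whose links join pairs of cells in $\Gamma$. The links absorbed into $P_{r,j}$ by \eqref{rP} are shorter than $r$, so they always have this property. Hence \eqref{flow} holds for these restricted quantities as well. Put
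\[
U_r(\f,\Gamma)=\sum_{j\le n}g^j\int_\T\V_{r,j}(x;\f,\Gamma)\,dx .
\]
Since $\gamma_{\e^H}\ge0$, we have $U_\e(X,\Gamma)\le\A_\e(X)$ for every $\Gamma$.

We say that $u_r(x;\f)$ is \emph{located} in the cell of $x$, and that every other term of $U_r$ is located in the cells of all its points. Let $U_r^\flat$ be the sum of the terms located only in flat cells. Define
\[
B_r(\f)=r^{\bar\kappa}\sum_{I\text{ wild}}w_r(\f,I)^2,\qquad
S_r(\f,\Gamma)=\exp\big(-U^\flat_r(\f,\Gamma)-r^{\kappa-a}\#\{\text{stretched cells}\}+B_r(\f)+r\big).
\]
For flat $\f$ this is $\exp(-U_r(\f,\Gamma)+r)$. For small $\e$ we have
\begin{equation}\label{term}
e^{-\A_\e(X)}\le S_\e(X,\Gamma)\qquad\text{if $X$ is flat at scale $\e$, or if $p<4$.}
\end{equation}
Indeed, for $p<4$ the omitted links are nonnegative. By Proposition \ref{pert}(i) and the bound on $a_\e$, the counterterm contributes at least $\e^{\kappa-a}$ on a stretched cell and at least $-\e^{\bar\kappa}$ on every cell.

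Now fix a step $R\to r$, a smooth function $\f$ and an admissible graph $\Gamma$ at scale $R$. Put
\[
Y=Y_{r,R},\qquad \psi=\f+Y,\qquad y_I=v_r(Y,I),\qquad \ell=\log(1/R).
\]
We regard $\Gamma$ also as a graph at scale $r$, with degrees at most $L^NR^{-\theta}$. Call an $r$-cell \emph{crowded} if it is near more than $R^{-\theta}$ of its $\Gamma$-neighbors for $\psi$. By Lemma \ref{dilute}, this has probability $O(R^\infty)$. Let $\Gamma'$ consist of the adjacent pairs and of the near pairs in $\Gamma$ that contain no crowded cell. This graph is admissible at scale $r$.

An event is \emph{local} if it depends only on $Y$ on at most $R^{-3\theta}$ of the sets $J^*$, where $J$ is an $R$-cell.

\begin{proposition}\label{step}
Let $R$ be small.
\begin{enumerate}
\item[(a)] Suppose either that $\f$ is flat and $\chi=\1\{\psi\text{ is flat}\}$, or that $p<4$ and $\chi=1$. Then, for every local event $\Lambda$ and every $\vartheta<1$,
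\[
\E[\chi S_r(\psi,\Gamma')]\le S_R(\f,\Gamma),\qquad \E[\chi\1_\Lambda S_r(\psi,\Gamma')]\le K_\vartheta\P(\Lambda)^\vartheta S_R(\f,\Gamma).
\]
\item[(b)] Suppose that $\f\in\G_R$ and $\Gamma=\Gamma_R(\f)$. There is an event $\Omega$ on which $\psi\in\G_r$ and $\|Y\|_\alpha\le R^\tau$, and such that
\[
\E\big[\1_\Omega e^{-U_r(\psi,\Gamma_r(\psi))}\big]\ge e^{-U_R(\f,\Gamma)-KR^2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Call an $R$-cell $J$ \emph{regular} if it is not wild and $L^{H-1}v_R(\f,J)\le r^{-a}/2$. Flat cells are regular. By \eqref{contr}, an $r$-cell $I$ inside a regular cell is flat for $\psi$ whenever $y_I\le\ell$, and this fails with probability $O(R^\infty)$.

Let $F$ be the sum of the terms of $U_r(\psi,\Gamma)$ that are located only in flat $r$-cells inside regular $R$-cells. Write $F=\sum_Jf_J$ and $f_J=\sum_jg^jf_{J,j}$, according to the $R$-cell of the base and the order.

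At most $R^{-C\theta}$ products of $r$-cells carry a connected list in $\Gamma$ through a given $R$-cell. Proposition \ref{pert} therefore gives $|f_{J,j}|\le R^{j\kappa-C\theta}$. The variable $f_J$ depends only on $Y$ near the cells within a bounded $\Gamma$-distance of $J$. So the $f_J$ have a dependency graph of degree at most $R^{-C\theta}$.

A term located in flat cells and having a link between cells that are neither near nor adjacent is $O(r^{\eta\nu-aQ(\nu)})$ on each product of cells. Hence
\begin{equation}\label{prune}
|U_r^\flat(\psi,\Gamma')-U_r^\flat(\psi,\Gamma)|\le R^{\bar\kappa}\#\{\text{crowded cells}\}+KR^2 .
\end{equation}

\emph{Step 1: the cumulant expansion.} We use the following bound from \cite[Chapter 9]{FMN}. Suppose that $\mathcal N$ random variables are bounded by $b$ and have a dependency graph of degree less than $\Delta$. Then the $l$th cumulant of their sum is at most $2^{l-1}l^{l-2}\mathcal N\Delta^{l-1}b^l$ in absolute value.

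It follows that the cumulant series of $\log\E e^{-F}$ converges, and that its terms with $l>n$ sum to $O(R^2)$. Among the terms with $l\le n$, those of total order greater than $n$ in $g$ sum to $O(R^{(n+1)\kappa-C\theta-N})=O(R^2)$. Therefore
\begin{equation}\label{cum}
-\log\E e^{-F}=\sum_J\sum_{j\le n}g^j\Phi_{J,j}+O(R^2).
\end{equation}
Here $\Phi_{J,j}$ is the right side of \eqref{flow} with $f_{J,j_1}$ in the first place and $\sum_{J'}f_{J',j_i}$ in the others. We have $|\Phi_{J,j}|\le R^{j\kappa-C\theta}$.

Suppose that all cells within a suitable bounded $\Gamma$-distance of $J$ are regular. Removing the restriction to flat $r$-cells then changes the relevant variables by $O(R^\infty)$ in $L^n$. By \eqref{flow},
\begin{equation}\label{ident}
\Phi_{J,j}=\int_J\V_{R,j}(x;\f,\Gamma)\,dx+O(R^\infty).
\end{equation}
In particular, $-\log\E e^{-F}=U_R(\f,\Gamma)+O(R^2)$ when $\f$ is flat.

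\emph{Step 2: comparison with the Gaussian law.} Let $\widetilde\E$ be the expectation weighted by $e^{-F}/\E e^{-F}$. Suppose that $\xi\ge0$ depends only on $Y$ on at most $iR^{-C\theta}$ of the sets $J^*$. Remove from $F$ the $f_J$ whose domains of dependence come within distance $R$ of these sets. This changes $F$ by at most $iR^{\kappa-C'\theta}$, and what remains is independent of $\xi$. Hence
\begin{equation}\label{dom}
\widetilde\E\,\xi\le2^i\,\E\,\xi .
\end{equation}

Put
\[
h_J=8R^{\bar\kappa}\sum_{I\subset J}\big(y_I^2\1\{y_I>\ell\}+\1\{I\text{ is crowded}\}\big),\qquad h=\sum_Jh_J .
\]
Expand $e^h=\prod_J(1+(e^{h_J}-1))$, apply \eqref{dom} to each term, and use $1+2(e^x-1)\le e^{2x}$. This gives
\[
\widetilde\E e^h\le\E e^{2h},\qquad \widetilde\E[\1_\Lambda e^h]\le2\,\E[\1_\Lambda e^{2h}].
\]
The $h_J$ split into $\Delta\le R^{-C\theta}$ classes of independent variables. So $\E e^{qh}\le\prod_J(\E e^{q\Delta h_J})^{1/\Delta}$ by H\"older's inequality. Now $\P(h_J\ne0)=O(R^\infty)$, the $y_I$ have Gaussian tails, and $\Delta L^NR^{\bar\kappa}\to0$. Thus $\E e^{qh}=1+O(R^\infty)$ for each fixed $q$. We conclude that
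\begin{equation}\label{hb}
\widetilde\E e^h\le1+O(R^\infty),\qquad\widetilde\E[\1_\Lambda e^h]\le K_\vartheta\P(\Lambda)^\vartheta .
\end{equation}

\emph{Step 3: flat $\f$.} If $\psi$ is also flat, then $U_r^\flat(\psi,\Gamma)=F$. The first case of (a) follows from \eqref{prune}, Step 1 and \eqref{hb}, because $r+KR^2\le R-R^2$.

For (b), let $\Omega$ be the event that no cell is crowded, all $y_I$ are at most $\ell$, $\sup|Y|\le R^H\ell$ and $\|Y\|_\alpha\le R^\tau$. Its complement is covered by polynomially many local events of probability $O(R^\infty)$. So $\widetilde\E\1_\Omega=1-O(R^\infty)$ by \eqref{dom}. When $\f$ is flat and $\sup|Y|\le R^H\ell$,
\begin{equation}\label{her}
\text{$r$-cells that are near for $\psi$ lie in $R$-cells that are near for $\f$,}
\end{equation}
since $r^{H-\eta}+KR^{H-a}\le R^{H-\eta}$. On $\Omega$ we therefore have $\Gamma_r(\psi)=\Gamma'$ and $\psi\in\G_r$. Now \eqref{prune} and Step 1 give (b).

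\emph{Step 4: arbitrary $\f$ when $p<4$.} Let $n_1$ be the number of regular stretched $R$-cells, and let $n_2$ be the number of $R$-cells that are neither regular nor wild. By \eqref{contr} and the choice of $\bar\kappa$,
\[
B_r(\psi)\le4L^{N-\bar\kappa-2\zeta}B_R(\f)+4r^{\bar\kappa}\sum_Iy_I^2\1\{y_I>\ell\}\le\tfrac14B_R(\f)+\tfrac12h .
\]

We compare $U_r^\flat(\psi,\Gamma)$ with $F$. The additional terms meet irregular $R$-cells. Those of order $j\ge2$ amount to at most $R^{2\kappa-C\theta}$ per irregular cell. The first-order links of length at least $r$ are nonnegative. It remains to consider $g\int_Iu_r$ for flat $r$-cells $I$ inside an irregular cell $J$. These terms have total absolute value at most $R^{\bar\kappa}$, which is negligible compared with the contribution of $J$ to $B_R(\f)$ if $J$ is wild.

If $J$ is not wild, then $r^{1-H}|\nabla\f|\ge r^{-a}/4$ throughout $J^*$. Each $I\subset J$ with $y_I\le\ell$ is then either stretched, or flat with $g\int_Iu_r\ge r^{\kappa-a}$ by Lemma \ref{stiff}. The cells with $y_I>\ell$ are paid for by $h$. With \eqref{prune}, we obtain
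\begin{equation}\label{s41}
-\log S_r(\psi,\Gamma')\ge F+\tfrac12L^Nr^{\kappa-a}n_2-\tfrac12B_R(\f)-h-r-KR^2 .
\end{equation}

Next we use \eqref{cum}. By \eqref{ident}, its terms with $j\ge2$ differ from those of $U_R^\flat(\f,\Gamma)$ by at most $R^{2\kappa-C\theta}$ per non-flat $R$-cell, up to a total error $O(R^\infty)$. For $j=1$ we have the identity
\[
\E u_r(x;\psi)+\int_{r\le|u|<R}c_R\,du=u_R(x;\f).
\]
Thus $\sum_J\Phi_{J,1}$ is, up to $O(R^\infty)$, the sum of three parts. The first is the integral of $u_R$ over the regular cells. The second consists of the nonnegative links of $\Gamma$ of length at least $R$ between regular cells. The third is minus the links of length in $[r,R)$ from a regular to an irregular cell.

By \eqref{first}, the third part is at most $KR^Nr^{N-Hd}=KL^Nr^\kappa$ in absolute value per irregular cell. On a regular stretched cell $J$, Lemma \ref{stiff} gives $g\int_Ju_R\ge2R^{\kappa-a}$. Hence
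\begin{equation}\label{s42}
-\log\E e^{-F}\ge U_R^\flat(\f,\Gamma)+R^{\kappa-a}n_1-KL^Nr^\kappa n_2-\tfrac12B_R(\f)-KR^2 .
\end{equation}
For small $R$ we have $\frac12L^Nr^{\kappa-a}-KL^Nr^\kappa\ge R^{\kappa-a}$, and $n_1+n_2$ is the number of stretched $R$-cells. The second case of (a) now follows from \eqref{s41}, \eqref{s42} and \eqref{hb}.
\end{proof}

We iterate Proposition \ref{step}. Start from a small scale $R_0$, and let $R_{i+1}$ be the largest power of $2$ not exceeding $R_i^{1+\theta}$. Given $\e\le R_1$, replace the last term that is at least $\e$ by $\e$, and discard the later terms. This gives a chain of steps.

Let $\Gamma_0$ be the graph of adjacent pairs, and let $\Gamma_{i+1}=\Gamma_i'$. Let $\mathscr F_i=\sigma(\f_{R_0},\dots,\f_{R_i})$. Let $\Sigma_i$ be $S_{R_i}(\f_{R_i},\Gamma_i)$ times the indicator that $\f_{R_0},\dots,\f_{R_i}$ are flat at their scales. Let $\Omega^\flat$ be the event that all fields in the chain are flat.

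By (a), $\Sigma_i$ is a supermartingale, and $\Sigma_0\le\exp(R_0^{-N})$. By \eqref{term}, every $\mathscr F_i$-measurable $\xi\ge0$ satisfies
\begin{equation}\label{super}
\int_{\Omega^\flat}\xi\,d\mu^\e\le\E[\xi\Sigma_i].
\end{equation}
Call an event \emph{rare at step $i$} if, given $\mathscr F_i$, it is covered by polynomially many (in $1/R_i$) local events, each of conditional probability $O(R_i^\infty)$. By (a), such an event $\Lambda$ satisfies
\begin{equation}\label{rare}
\mu^\e(\Lambda\cap\Omega^\flat)\le K(R_0)\,R_i .
\end{equation}

Finally, start the chain at a scale $R$ from a function $\f\in\G_R$, with the graph $\Gamma_R(\f)$. Iterating (a) and (b), we get
\begin{equation}\label{two}
\E\big[e^{-\A_\e(\f+Y_{\e,R})};\,\Omega^\flat\big]=\exp\big(-U_R(\f,\Gamma_R(\f))+O(R)\big),
\end{equation}
and the same holds under the additional restriction $\|Y_{\e,R}\|_\alpha\le2R^\tau$. At the end of the lower bound we used that $\A_\e(X)=U_\e(X,\Gamma_\e(X))+O(\e^2)$ for flat $X$, which follows as in \eqref{prune}.

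\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T1}]
The weight $e^{-\A_\e}$ depends only on $X$, so it does not change conditional laws given $X$. Let $A\ge1$ and $R_0\le cA^{-80/a}$. By Lemma \ref{hidden}, on $\{\|X\|_\alpha\le A\}$,
\begin{equation}\label{cond}
\P\Big(\max_Iv_{R_i}(\f_{R_i},I)\le R_i^{-a/16}\text{ for all }i\ \Big|\ X\Big)\ge1-R_0 .
\end{equation}
The event in \eqref{cond} is contained in $\Omega^\flat$. Take $R_0\asymp A^{-80/a}$. Then \eqref{super} gives
\[
\mu^\e(\|X\|_\alpha\le A)\le2\exp(R_0^{-N})\le\exp(KA^C).
\]
If $\e>R_1$, the same bound follows directly from Proposition \ref{pert}(i) at scale $\e$.

Now let $F$ be bounded by $1$, $1$-Lipschitz, and supported in the ball of radius $A$. By \eqref{cond} and the bound just proved, restricting $\int F\,d\mu^\e$ to $\Omega^\flat$ changes it by at most $K(A)R_0$. Fix $R_0$, and then a scale $\rho$ of the chain.

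For a scale $r\le\rho$ of the chain, an $r$-cell $I$ and a $\rho$-cell $J$, let $Z_r(I,J)$ be the number of $r$-cells in $J$ that are near $I$ for $\f_r$. Clearly $Z_\rho\le1$. Suppose that $\f_R$ is flat and $\max Z_R\le R^{-\theta/2}$. By \eqref{her} and Lemma \ref{dilute}, the event $\max Z_r>r^{-\theta/2}$ is rare at the next step.

By \eqref{rare}, the bound $\max Z_r\le r^{-\theta/2}$ therefore holds at all later scales, outside a subset of $\Omega^\flat$ of measure at most $K(R_0)\rho$. Once $r$ is so small that $\rho^{-N}r^{-\theta/2}+3^N\le r^{-\theta}$, it implies that $\f_r\in\G_r$. In the same way, $\|X-\f_r\|_\alpha\le2r^\tau$ outside a subset of $\Omega^\flat$ of measure at most $K(R_0)r$.

Take such a scale $r=R_i$. Let $\Lambda_r$ be the event that $\f_r\in\G_r$ and that the earlier fields in the chain are flat. Conditioning on $\mathscr F_i$ and using \eqref{two}, we find for all small $\e$ that
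\[
\Big|\int F\,d\mu^\e-\E\big[\1_{\Lambda_r}F(\f_r)\,e^{-U_r(\f_r,\Gamma_r(\f_r))}\big]\Big|\le K(A)R_0+K(R_0)(\rho+r^\tau).
\]
In the expectation only $U_r$ depends on $\e$. By Proposition \ref{pert}, it is bounded on $\Lambda_r$ and converges as $\e\to0$. The right side can be made arbitrarily small by choosing $R_0$, $\rho$ and $r$ in turn.

Hence, for every Lipschitz cutoff function with bounded support, its product with the image of $\mu^\e$ is Cauchy in the bounded Lipschitz metric. Since $\mathscr C^\alpha$ is complete and separable, these products converge weakly. Their limits are consistent and define $\mu_g$.

For every $\delta>0$, Anderson's inequality gives $\P(\|\f_R\|_\alpha<\delta)\ge\P(\|X\|_\alpha<\delta)>0$. With Lemma \ref{dilute} and \eqref{two}, this shows that $\mu_g\ne0$. The last assertion of the theorem follows from the bound on the mass of balls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
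The form of the counterterm was noted after Proposition \ref{pert}. We first show that $\E e^{B_R(\f_R)}<\infty$ for small $R$. By \eqref{contr} and the Cauchy--Schwarz inequality,
\[
B_R(\f_R)\le K\log(1/R)\sum_{R<r\le r_0}R^{\bar\kappa}(r/R)^{N-2\zeta}\sum_{r\text{-cells }J}w_r(Y^r,J)^2,
\]
apart from an analogous term for $\f_{r_0}$. The scales are independent. At each scale the summands are squares of variables with Gaussian tails, and they have a dependency graph of bounded degree. The coefficients tend to $0$ uniformly as $R\to0$, because $N-\bar\kappa<2\zeta$. This proves the claim.

Since $p<4$, we may now omit all flatness indicators from $\Sigma_i$, \eqref{super} and \eqref{rare}. In particular the total masses of the $\mu^\e$ are bounded for small $\e$, and $\mu^\e(\|X-\f_\rho\|_\alpha>1)\le K\rho$ for each scale $\rho$ of a fixed chain. Starting a chain at $\rho$ gives
\[
\mu^\e(\|\f_\rho\|_\alpha>A)\le K(\rho)\,\E\big[e^{B_\rho(\f_\rho)};\|\f_\rho\|_\alpha>A\big],
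\]
which tends to $0$ as $A\to\infty$. Thus $\lim_{A\to\infty}\limsup_{\e\to0}\mu^\e(\|X\|_\alpha>A)=0$, and the theorem follows from Theorem \ref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By the Cameron--Martin formula and Theorem \ref{T1}, the integral in the statement equals
\[
\mathcal Z(\lambda)=\lim_{\e\to0}\E\big[F(X)e^{-\A_\e(X+\lambda h)}\big].
\]
Choose $R$ with $\lambda R^{1-H}\asymp R^{-a/8}$, and put $\psi=\f_R+\lambda h$. Let $\Lambda$ be the event that $\max_Iv_R(\f_R,I)\le R^{-a/16}$. Below, $U_R$ and $u_R$ denote their limits as $\e\to0$.

We claim that, uniformly on $\Lambda$,
\begin{equation}\label{asym}
\int_\T u_R(x;\psi)\,dx=\lambda^p(W(h)+o(1)).
\end{equation}
We have $\lambda^p\asymp R^{\kappa-N-pa/8}$, and the monomials in $\Q_1$ have degree less than $p$. So Proposition \ref{pert}(i), with $\kappa'$ close enough to $\kappa$, gives $P_{R,1}(\psi;x)=o(\lambda^p)$.

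In the integral of $c_R-\Loc_1c_R$ over $|u|<R$, replace $u$ by $\rho u$, where $\rho=\lambda^{-1/(1-H)}$. This produces the factor $\rho^{N-Hd}=\lambda^p$. The function $\rho^{-H}\psi(x+\rho\,\cdot)$ has gradient $\nabla h(x)+O(R^c)$ at $0$, and its higher derivatives are $O(R^c)$. Also $\rho^{-H}\sigma_R(\rho u)\to|u|^H$. The rescaled integrand therefore tends to the integrand of $W(h)$.

For $|u|\le1$ it is $O(|u|^{d_1-Hd})$ by Taylor's formula. For $|u|\ge1$, the monomials containing a higher derivative contribute $O(R^c\log(1/R))$ in total. The other terms are $O(|u|^{2\lfloor p/2\rfloor(1-H)-Hd})$, which is integrable because $p$ is not an even integer. Dominated convergence proves \eqref{asym}.

On $\Lambda$, the terms of $U_R(\psi,\Gamma)$ of order $j\ge2$ sum to $O(R^{2\kappa-N-C\theta})=o(\lambda^p)$ for every admissible $\Gamma$. The first-order links of length at least $R$ are nonnegative, and their expected total is at most $KR^{\kappa-N}$. So they sum to $o(\lambda^p)$ with probability tending to $1$.

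For the upper bound, use \eqref{cond} with $R_0=R$, and then \eqref{super} with $\lambda h$ added to all the fields. This gives
\[
\mathcal Z(\lambda)\le K\,\E\big[\1_\Lambda e^{-U_R(\psi,\Gamma_0)}\big]\le e^{-g\lambda^p(W(h)+o(1))}.
\]
For the lower bound, restrict to the event that $\Lambda$ occurs, $\psi\in\G_R$, $\|\f_R\|_\alpha$ is small, and the long links sum to $o(\lambda^p)$. By Lemma \ref{dilute}, its probability is bounded below. Now \eqref{two} gives the matching bound.

For the law of $X$ the integral in the statement does not depend on $\lambda$, so the assertions about proportionality follow. If $p>2$ and $\lfloor p/2\rfloor$ is even, then $W(h)<0$. In that case
\[
\mu_g(\lambda h+\operatorname{supp}F)\ge\exp(c\lambda^p-K\lambda^2)\to\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Put $\delta_m=mN-(m-1)Hd$. Only the largest $m$ with $\delta_m>0$ and the smallest $m$ with $\delta_m<0$ matter. We may therefore assume that $\eta$ and $a$ were chosen small in terms of $\theta$ and these two numbers.

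Fix a ball in $\mathscr C^\alpha$. By \eqref{cond} we may work on $\Omega^\flat$, at a cost that tends to $0$ with $R_0$. Fix a scale $\rho=R_i$ of the chain. By \eqref{rare}, at a further cost $K(R_0)\rho$, we may assume that $\sup|X-\f_R|\le2R^H\log(1/R)$ at all scales $R\le\rho$ of the chain.

Let $\mathscr O(\delta,\delta')$ be the open set of functions for which there are $m$ points at mutual distances greater than $\delta$ whose values have diameter less than $\delta'$.

\emph{Case 1: $\delta_m<0$.} Take $\rho$ small compared with $\delta$. Let $\mathcal N_l$ count the $m$-tuples of $R_l$-cells whose $\rho$-ancestors are at mutual distances at least $\delta/2$, and whose ancestors are mutually near at every scale of the chain from $\rho$ to $R_l$. By Lemma \ref{anti} and Proposition \ref{step}(a), with $\vartheta$ close to $1$,
\[
\E[\mathcal N_{l+1}\Sigma_{l+1}\,|\,\mathscr F_l]\le KL^{mN}(r^{-\eta d}L^{-Hd})^{\vartheta(m-1)}\mathcal N_l\Sigma_l\le\tfrac12\mathcal N_l\Sigma_l ,
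\]
where $r=R_{l+1}$ and $L=R_l/r$. If $X\in\mathscr O(\delta,R_l^H)$, then $\mathcal N_l\ge1$. Use \eqref{super} and the portmanteau theorem, and then let $l\to\infty$, $\rho\to0$ and $R_0\to0$. This gives $\mu_g(\bigcap_{\delta'}\mathscr O(\delta,\delta'))=0$ for every $\delta>0$.

\emph{Case 2: $\delta_m>0$.} Call an $m$-tuple of $R$-cells \emph{tight} if the values of $\f_R$ at their centers are within $R^H$ of the first one. Call a family of tuples \emph{separated} if all its cells are pairwise nonadjacent. Put $k_R=\lceil R^{-\theta'}\rceil$, where $\theta'=\min\{\theta,\delta_m/4\}$. We show that, outside rare events, there is a separated family of $k_R$ tight tuples at every scale $R<\rho$ of the chain, each descending from a tuple of the preceding family.

For the first step $\rho\to r$, choose $Kk_r$ pairwise nonadjacent $\rho$-cells, with $K$ large. In each, choose $m$ nonadjacent $r$-cells within distance $O(r)$ of one another. Since $\f_\rho$ is flat, it varies by $o(r^H)$ over each such tuple. The tuples are therefore tight independently, each with probability at least $c$. Obtaining fewer than $k_r$ tight tuples is rare.

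For a later step $R\to r$, fix a tight tuple, and let $\mathcal N$ be the number of its tight descendants. Counting only subcells within distance $R^{1+a}$ of the centers gives $\E\mathcal N\ge cR^{amN}L^{\delta_m}$.

Consider two descendants $(I_b)$ and $(I'_b)$. Put $D_b=1+|x_{I_b}-x_{I'_b}|/r$, and let $b_0$ minimize $D_b$. Condition on $Y$ in the $b_0$th cell. By Lemma \ref{anti}, both descendants are tight with probability at most $K\prod_{b\ne b_0}(LD_b)^{-Hd}$. Summing over $D_b\ge D_{b_0}$ and then over $D_{b_0}$ gives $\E\mathcal N^2\le KL^{2\delta_m}$. By the Paley--Zygmund inequality, $\mathcal N\ge cR^{amN}L^{\delta_m}$ with probability at least $cR^{2amN}$.

The proof of Lemma \ref{dilute}, with radius $2r^H$, shows that with probability $1-O(R^\infty)$ each $r$-cell belongs to at most $L^{\delta_m/4}$ of these tight descendants. A greedy selection then gives a separated family of at least $L^{\delta_m/2}$ of them, with probability at least $cR^{2amN}$. These trials are independent for the $k_R$ tuples. Since $a$ is small, the event that they yield fewer than $k_r$ tuples in all is rare.

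By \eqref{rare}, outside a set of measure $K(R_0)\rho$ we thus have
\[
X\in\mathscr O\big(R_{i+1}/2,\,KR_l^{H-a}\big)
\]
for every fixed $l>i$ and all small $\e$. Apply the portmanteau theorem to the closure of this set, and let $l\to\infty$. By compactness of $\T$, a function in all these closures has an $m$-multiple point. Letting $\rho\to0$ and then $R_0\to0$ completes the proof.
\end{proof}

\section{Examples}

\subsection{Polymers}

Let $N=1$. If $d\ge3$, then $Hd<2$ implies $p<3$. Theorem \ref{T2} therefore gives a self-repelling probability measure for all $H\in(1/d,2/d)$ and all $g>0$. For $d\ge4$ the counterterm is a constant. For $d=3$ the stiffness term $a_\e\int|\nabla_\e X|^2$ enters when $3/5\le H<2/3$. The case $d=3$, $H=1/2$ is the model of \cite{W80,B93} for a closed loop.

For $d=2$, Theorem \ref{T1} applies to every $H\in(1/2,1)$. The measure is finite for $H<5/6$, and it has infinite mass for $5/6<H<7/8$.

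\subsection{Membranes}

Let $N=2$. If $d\ge8$, then $Hd<4$ implies $p<4$. We obtain a probability measure for all $H\in(2/d,4/d)$, that is, up to the critical dimension for double points.

For $d=3$, Theorem \ref{T1} applies to every $H\in(2/3,1)$. A constant counterterm suffices for $H<4/5$, and one stiffness term is added for $4/5\le H<6/7$. In both cases the limit is a probability measure after normalization. For $6/7<H<8/9$ the limit has infinite mass.

\end{document}
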